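\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2cm]{geometry}
\usepackage{hyperref}

\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\def\ZZ{\mathbb{Z}}
\def\RR{\mathbb{R}}
\def\CCC{\mathcal{C}}
\def\MMM{\mathcal{M}}
\def\RRR{\mathcal{R}}
\def\pp{\mathfrak{p}}
\def\rr{\mathfrak{r}}
\def\eps{\varepsilon}

\title{Primality of typical interval exchanges of type W\\
{\normalsize Hyperelliptic components and a geometric dichotomy}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that almost every symmetric exchange of an odd number $d\geq5$ of intervals is prime. More generally, we decide for each permutation of type W whether almost every interval exchange with that permutation is prime. The only obstruction is a pair of homologous cylinders separating the singularities at the two ends of the interval. The main step is a theorem on three parallel trajectories of a translation surface, which is proved by following their closest horizontal approaches through all scales.
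\end{abstract}

\tableofcontents

\section{Introduction}
A measure preserving transformation is \emph{prime} if its only invariant sub-$\sigma$-algebras are the trivial one and the full one. This paper studies primality of typical interval exchange transformations (IETs).

We first describe, in \S\ref{s:torus}, a mechanism which creates factors on a torus with two marked points. The main results, stated in \S\ref{s:results}, say that for permutations of type W there are no factors unless this mechanism can be reproduced on the associated surfaces. In hyperelliptic components of higher genus it cannot (see \S\ref{s:examples}).

\subsection{The torus with two marked points}\label{s:torus}
Fix an even integer $M>0$ and a much larger even integer $a$. Consider the rotation of $\RR/\ZZ$ by $1/a$ and the arc $[0,M/a)$. Most orbits of length $a/2$ visit this arc either $0$ or $M$ times, while every orbit of length $a$ visits it exactly $M$ times.

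Suspend the rotation to a flat torus and mark the two ends of the arc. Closing the orbits of length $a/2$ horizontally gives loops which are all homologous on the torus. Their intersection number with the arc, however, takes two values, and these \emph{alternate} along an orbit. If this intersection number measures the time of an IET $T$, some power $T^j$ behaves like $T^{M/2}$ on one half of the space and like $T^{-M/2}$ on the other half, while $T^{2j}$ is close to the identity. Repeating this at a sequence of scales produces an involution which commutes with $T$, and hence a factor.

\subsection{Split permutations and main results}\label{s:results}
Let $\pi$ be an irreducible permutation of $d$ letters, and let $T=T_{\lambda,\pi}$ be the IET of $I=[0,1)$ with length vector $\lambda$. It preserves Lebesgue measure $\mu$. The zippered rectangles of Veech \cite{V82a} realize $T$ as the first return map of the vertical flow on a translation surface $X$. The set $\Sigma$ of singularities of $X$ may contain points of angle $2\pi$. The left endpoint of $I$ is a singularity $p_-$, and a vertical side of the last rectangle joins the right endpoint to a singularity $p_+$.

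The permutation is of \emph{type W} if $p_-\neq p_+$. Equivalently, $(1,\dots,1)$ is not in the image of the intersection matrix $\Omega_\pi$. These are the permutations for which Veech proved that almost every IET is weakly mixing \cite{V84}. Label the singularities, and let $\MMM(\pi)$ be the connected component of the stratum of labelled surfaces which contains the suspensions of $\pi$.

\begin{definition}[split permutation]
A permutation $\pi$ of type W is \emph{split} if some surface in $\MMM(\pi)$ has two disjoint cylinders whose core curves together separate $p_-$ from $p_+$.
\end{definition}

Our main result is the following.

\begin{theorem}\label{thm:prime}
Let $\pi$ be a permutation of type W which is not split. Then $T_{\lambda,\pi}$ is prime for Lebesgue almost every $\lambda$.
\end{theorem}

The converse is much easier, and shows that the hypothesis is sharp.

\begin{theorem}\label{thm:split}
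Let $\pi$ be split. Then, for almost every $\lambda$, the map $T_{\lambda,\pi}$ commutes with a measure preserving involution other than the identity. In particular it is not prime.
\end{theorem}

\subsection{Hyperelliptic components and other examples}\label{s:examples}
\begin{corollary}\label{cor:examples}
Almost every IET with permutation $\pi$ is prime in each of the following cases:
\begin{itemize}
\item[(i)] $\pi$ is the symmetric permutation $i\mapsto d+1-i$ with $d\geq5$ odd, or any permutation of type W whose suspensions lie in a hyperelliptic component $\mathcal H^{hyp}(g-1,g-1)$ with $g\geq2$;
\item[(ii)] $\pi$ is of type W and the zeros of odd order are exactly $p_-$ and $p_+$.
\end{itemize}
\end{corollary}

In genus one, on the other hand, every permutation of type W is split. So $d=3$ is the only exception among symmetric permutations of an odd number of letters.

\subsection{Comparison with other results in the literature}
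Veech \cite{V82b} introduced simplicity, a property of self-joinings, as a tool for proving primality, and asked whether almost every IET is simple. Simple IETs were constructed by del Junco \cite{dJ}, by Ferenczi, Holton and Zamboni \cite{FHZ}, and by Ferenczi and Zamboni \cite{FZ}. The last construction uses the induction for symmetric IETs which Delecroix and Ulcigrai \cite{DU} interpreted as diagonal changes on hyperelliptic surfaces. Robertson \cite{Ro} proved that linearly recurrent IETs of type W are mildly mixing. These results concern special length vectors.

For typical length vectors, Chaika and Eskin \cite{CE} showed that exchanges of three intervals are not simple. Chaika and Kra \cite{CK} conjectured that they are nevertheless prime, and described the question for more intervals as out of reach. By Theorem~\ref{thm:split} the answer is negative for three intervals, while by Theorem~\ref{thm:prime} it is positive for whole Rauzy classes of labelled surfaces in every genus $g\geq2$. We do not treat permutations which are not of type W, and we do not decide whether the IETs of Theorem~\ref{thm:prime} are simple.

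Several ingredients come from earlier work.
\begin{itemize}
\item The reduction of primality to a question on almost periods goes back to King \cite{Ki}. We use it in the form given in \cite{CE}, as is done in \cite{CK}.
\item Going around $p_-$ shifts time by one unit. This plays the role of the spacer in Chacon's map, as in \cite{V84,Ro}.
\item The counting argument of \S\ref{s:short} is in the spirit of the parameter exclusion of Avila and Forni \cite{AF}.
\item The proof of Theorem~\ref{thm:split} follows the method of successive approximation by powers used in \cite{CE}. Ageev \cite{Ag} obtained the same conclusion for Baire generic transformations.
\end{itemize}
The central new ingredient is Theorem~\ref{thm:three}, which excludes the alternation of \S\ref{s:torus} in non-split components, uniformly over any range of scales. Its proof uses an inhomogeneous analogue of the geometric best approximations of \cite{DU}, in which saddle connections are replaced by horizontal segments joining two trajectories.

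\subsection{Structure of the paper}
In \S\ref{s:curves} we prove that the permutations of Corollary~\ref{cor:examples} are not split, and we study homologous curves in non-split components. In \S\ref{s:three} we prove the theorem on three trajectories. These two sections are purely geometric.

In \S\ref{s:periods} we consider an integer $t$ such that $T^t$ almost preserves a given function. We show that, at each stage of the Rauzy--Veech induction, $T^tx$ is close to a small shift of $x$ along its orbit. In \S\ref{s:prime} we use Theorem~\ref{thm:three} to see that the shift is the same at $x$ and at $T^tx$. Shifts then add up along the multiples of $t$. As they are bounded they must vanish, and Theorem~\ref{thm:prime} follows. Theorem~\ref{thm:split} is proved in \S\ref{s:split}.

\section{Homologous curves in non-split components}\label{s:curves}
We first derive Corollary~\ref{cor:examples} from Theorem~\ref{thm:prime}. We then list some other configurations of curves which cannot separate $p_-$ from $p_+$.

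\subsection{Examples, proof of Corollary~\ref{cor:examples}}
Suppose that the cores of two cylinders cut a surface into two parts $R\ni p_-$ and $R'\ni p_+$. By the Gauss--Bonnet formula, the orders of the zeros in $R$ add up to twice the genus of $R$. This is impossible in case (ii).

In case (i) take the middle curves of the two maximal cylinders. The hyperelliptic involution preserves each maximal cylinder \cite[\S3.1.2]{DU} and exchanges the two sides of its middle curve. It therefore exchanges $R$ and $R'$, so the interior of $R$ embeds in the quotient sphere. Then $R$ has genus zero and cannot contain a zero of order $g-1$. Finally, the symmetric permutation of $2g+1$ letters belongs to $\mathcal H^{hyp}(g-1,g-1)$. It is of type W because $(1,-1,1,\dots,1)$ lies in $\ker\Omega_\pi$ and has sum $1$. \qed

\subsection{Pairs of curves and parallelograms}
Until the end of \S\ref{s:prime}, $\pi$ is of type W and not split, and $X\in\MMM(\pi)$. All cycles are piecewise linear and avoid $\Sigma$. We write $c\sim c'$ if $c$ and $c'$ are homologous in the closed surface $X$. We call them \emph{equivalent}, and write $c\approx c'$, if they also have the same intersection number with an arc from $p_-$ to $p_+$. This means that $c-c'$ bounds a $2$-chain with equal multiplicities at $p_-$ and $p_+$.

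\begin{lemma}\label{lem:pair}
\begin{itemize}
\item[(i)] Two disjoint homologous simple closed curves which are transverse to the same direction are equivalent.
\item[(ii)] Let $c\sim0$ be a simple closed curve with four sides, whose successive directions are $\theta$, $\theta'$ and their opposites. Then $c\approx0$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Cut $X$ along each curve and insert the band swept out by translating that curve in the transverse direction. This is a deformation within $\MMM(\pi)$. Wide enough bands contain closed geodesics. Since $\pi$ is not split, these do not separate $p_-$ from $p_+$.

(ii) Let $R$ be the subsurface bounded by $c$ on the inner side of its corners. Trajectories in direction $\theta$ enter $R$ through one side and leave through the opposite side. By recurrence, some thin band of trajectories leaves $R$ and comes back without meeting $\Sigma$. The union of $R$ and this band has two boundary curves, and after a small perturbation both are transverse to $\theta'$. Now apply (i).
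\end{proof}

\subsection{Passages between homologous cylinders}\label{s:passages}
Let $\gamma\in H_1(X,\ZZ)$ be the class of a closed geodesic with holonomy $(w,-v)$, where $v,w>0$. Let $\CCC$ be the union of all closed geodesics of class $\gamma$. It consists of finitely many open cylinders, arranged cyclically, with one component of $X\setminus\CCC$ between each cylinder and the next. As $\pi$ is not split, $p_-$ and $p_+$ lie in the same component $Z_0$. Upward and rightward trajectories cross all these cylinders in the same sense.

Consider a cycle made of horizontal and vertical sides, with all corners in $\CCC$. A \emph{passage} is a crossing of $Z_0$ by one of its sides.

\begin{lemma}[two passages]\label{lem:passages}
If such a cycle $c$ satisfies $c\sim0$ and has at most two passages, then $c\approx0$.
\end{lemma}

\begin{proof}
Add thin collars to $Z_0$ to get a subsurface $Z$, free of corners, bounded by two closed geodesics: its entrance and its exit. Passages are arcs from the entrance to the exit. If there are none, a $2$-chain bounded by $c$ is constant on $Z$ and we are done. Otherwise there are two, $e$ and $e'$, which $c$ traverses in opposite senses and which are homologous in $(Z,\partial Z)$. It suffices to complete $e'-e$ by arcs of $\partial Z$ to a cycle equivalent to a multiple of the exit curve, since this reduces the statement to the case without passages.

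Suppose that $e$ and $e'$ are parallel and distinct. They cut $Z$ into two parts, and Lemma~\ref{lem:pair}(ii) applies to the boundary of either part.

Suppose now that $e$ is vertical and $e'$ is horizontal. Form the loop which follows $e'$, then the exit in the direction of $\gamma$, then $e$ downwards, and then the entrance in the direction of $\gamma$. The form $dx-dy$ is positive along it. Resolve its crossings according to the orientation. We obtain disjoint simple closed curves in $Z$ along which $dx-dy$ is still positive, and whose sum is homologous in $Z$ to a multiple of the exit curve. So their complement in $Z$ carries a locally constant function which jumps by $1$ across each curve.

Each curve contains an arc which leaves $e$ to the right. A vertical passage just to the right of $e$ therefore meets every curve, and always in the same sense. The function is monotone along this passage, so it has a different pair of values on the two sides of each curve. Hence each single curve bounds a subsurface together with the exit curve. By Lemma~\ref{lem:pair}(i) each is equivalent to the exit curve.
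\end{proof}

\section{Best approximations between three trajectories}\label{s:three}
We state the geometric theorem in \S\ref{s:statement}. In \S\ref{s:free} we treat the scales at which many horizontal segments join the trajectories. At the other scales the trajectories spiral in homologous cylinders, as shown in \S\ref{s:spiral}. The proof is completed in \S\ref{s:cross}. In this section $C$ denotes constants which depend only on the stratum.

\subsection{Links and the statement}\label{s:statement}
Assume that $X$ has no horizontal saddle connection, and let $\psi$ be its horizontal flow. Let $\xi_0,\xi_1,\xi_2:[0,b_1]\to X\setminus\Sigma$ be disjoint embedded upward vertical segments of unit speed. Let $G\subset[0,b_1]$ be measurable, and suppose that for some $u\in\RR$ the following holds for $k=0,1$.
\begin{itemize}
\item[(H1)] For $s\in G$ we have $\xi_{k+1}(s)=\psi_u\xi_k(s)$.
\item[(H2)] For $s,s'\in G$, the loop formed by $\xi_k[s,s']$, $\xi_{k+1}[s,s']$ and the two segments given by (H1) is homologous to zero in $X$.
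\end{itemize}
We discard the countably many times whose horizontal leaves meet $\Sigma$.

Put $S\xi_k(s)=\xi_{k+1}(s)$. Consider a cycle $c$ made of arcs of $\xi_0\cup\xi_1$ and of horizontal segments whose ends lie on $\xi_0\cup\xi_1$ at times in $G$. Applying $S$ to the arcs and $\psi_u$ to the segments gives a cycle $Sc$, and $Sc\sim c$ by (H2). We call $c$ \emph{clean} if $Sc\approx c$. Clean cycles form a group. Two horizontal segments joining $\xi_0$ to $\xi_1$, with end times in $G$, are \emph{matched} if the cycle they form with arcs of $\xi_0$ and $\xi_1$ is clean. This is an equivalence relation.

A \emph{window} is an interval $J\subset[0,b_1]$. The set $\xi_0(J)\cup\xi_1(J)$ cuts the horizontal leaves into \emph{return segments}. We measure a set of segments by the Lebesgue measure of their left ends, which is also that of their right ends.

\begin{definition}[link]
A \emph{link} of $J$ is a return segment with one end on $\xi_0$ and the other on $\xi_1$. A link $\kappa$ is \emph{free} if its end times are in $G$ and the interiors of $\kappa$ and $S\kappa$ miss $\xi_0(J)\cup\xi_1(J)\cup\xi_2(J)$. We write $N(J)$ for the measure of the set of all links, and $N(b)=N([0,b])$.
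\end{definition}

Each link of $J$ contains a link of any larger window. So $N$ is increasing, and it is also continuous.

\begin{theorem}[three trajectories]\label{thm:three}
There is $\eps_*>0$, depending only on the stratum, with the following property. Let $0<b_0\leq b_1$ and suppose that $|[0,b]\setminus G|\leq\eps_*b$ for all $b\in[b_0,b_1]$. Suppose also that the free links of $[0,b_i]$ have measure at least $b_i/2$ for $i=0,1$. Then every free link of $[0,b_0]$ is matched with every free link of $[0,b_1]$.
\end{theorem}

\subsection{Free links}\label{s:free}
We will use the following remark. Take $s\in G$, the return segment of $\xi_0(J)\cup\xi_1(J)$ starting at $\xi_k(s)$, and the return segment of $\xi_1(J)\cup\xi_2(J)$ starting at $\xi_{k+1}(s)$. If both end at times in $G$, then by (H1) neither is longer than the other. Since first return maps preserve measure, we get:
\begin{equation}\label{eq:conj}
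\text{$S$ identifies the two sets of return segments, up to measure $C|J\setminus G|$.}
\end{equation}
The same holds for the returns to a single segment $\xi_k(J)$.

\begin{lemma}\label{lem:exist}
There is $c_0>0$, depending only on the stratum, such that if $|J\setminus G|\leq c_0N(J)$, then the free links of $J$ have measure at least $c_0N(J)$.
\end{lemma}

\begin{proof}
Links have at most $r$ different lengths, where $r$ depends only on the stratum. Let $n_i$ be the measure of the links with the $i$-th smallest length, and consider one such link $\kappa$. If $\kappa$ crosses $\xi_2(J)$, its piece between $\xi_1$ and the nearest crossing is the image under $S$ of a shorter link, apart from the exceptions in \eqref{eq:conj}. If $S\kappa$ crosses $\xi_0(J)$, its piece between $\xi_1$ and the nearest crossing is itself a shorter link, with the same proviso. Both assignments are injective and preserve measure. So if $n_*$ is the measure of the free links,
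\[
n_i\leq n_*+C|J\setminus G|+2\sum_{j<i}n_j .
\]
Hence $N(J)\leq3^r(n_*+C|J\setminus G|)$.
\end{proof}

We call $J$ \emph{linked} if $N(J)>0$ and $|J\setminus G|\leq c_0N(J)$.

\begin{lemma}\label{lem:match}
Any two free links of a linked window are matched. The same holds for free links of two windows $J\subset J'$ which are joined by a continuous increasing family of linked windows.
\end{lemma}

\begin{proof}
By passing through a third free link, we may assume that the two links lie on different leaves. Their cycle $c$ is then a simple closed curve with four sides, and $Sc$ is a simple closed curve whose sides have the same directions. By freeness, $c\cap Sc$ is empty or is a connected subset of $\xi_1$. The two curves have zero intersection number. So moving the side of $c$ on $\xi_1$ slightly to the left or to the right makes them disjoint.

If the two vertical sides of $c$ point the same way, a small perturbation makes both curves transverse to the horizontal direction, and Lemma~\ref{lem:pair}(i) gives $Sc\approx c$. If the two horizontal sides point the same way, we use the vertical direction instead.

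In the remaining case all turns of $c$ and $Sc$ have the same sense. Along $\xi_1$, the inner side of one curve is on the left and the inner side of the other is on the right. So one component of $X\setminus(c\cup Sc)$ is adjacent to both outer sides. A $2$-chain bounded by $Sc-c$, normalized to vanish on this component, takes the values $1$ and $-1$ on the two inner sides. Hence each curve separates $X$, and $c\approx0\approx Sc$ by Lemma~\ref{lem:pair}(ii).

For the second statement, a free link of a window remains a free link of any smaller window containing its end times. By Lemma~\ref{lem:exist}, two windows of the family whose lengths differ by less than $c_0N(J)/4$ have a common free link.
\end{proof}

\subsection{Windows with few links}\label{s:spiral}
Let $J=[0,b]$. For $s\in J$, let $\sigma_k(s)$ be the rightward horizontal segment from $\xi_k(s)$ to its first return to $\xi_k(J)$. We call $s$ \emph{ordinary} if the following conditions hold:
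\begin{itemize}
\item the three segments end at the same time $s^+$, with $s,s^+\in G$ and $\sigma_{k+1}(s)=S\sigma_k(s)$;
\item $\sigma_k(s)$ misses $\xi_l(J)$ whenever $|k-l|=1$.
\end{itemize}
By \eqref{eq:conj}, the other times have measure $m_0\leq C(N(b)+|J\setminus G|)$.

For ordinary $s$, close $\sigma_k(s)$ along $\xi_k$ to get a simple closed curve $c_k(s)$. These three curves are homologous and have nonzero holonomy. The disjoint curves $c_0(s)$ and $c_1(s)$ thus cut $X$ into two \emph{regions}. One of them, $R(s)$, contains the part of $\xi_0(J)$ after the times $s,s^+$ and the part of $\xi_1(J)$ before them. The other, $R'(s)$, contains the two remaining parts. The same description applies to $c_1(s)$ and $c_2(s)$.

\begin{lemma}\label{lem:spiral}
Put $m=C(N(b)+|J\setminus G|)$ for a suitable $C$, and suppose that $m<b/10$.
\begin{itemize}
\item[(i)] All curves $c_k(s)$ have the same class $\gamma$, with holonomy $(w,-v)$, where $w>0$ and $0<|v|\leq m$.
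\item[(ii)] We have $N(b')\leq2|v|$ for $b'\leq3b/4$.
\item[(iii)] Let $\CCC$ be the union of the closed geodesics of class $\gamma$. Call $s$ \emph{deep} if $[s-3|v|,s+3|v|]$ is contained in $J$ and is mapped into $\CCC$ by each $\xi_k$. Then all times outside a set of measure at most $m$ are ordinary and deep.
\end{itemize}
\end{lemma}

\begin{proof}
(i) For ordinary $s,s'$ the curves $c_0(s)$ and $c_1(s')$ are disjoint. So $c_0(s)$ and $c_0(s')$ have zero intersection number, which means that $s\mapsto s^+$ preserves the order of ordinary times. It also preserves measure, and therefore $|s^+-s|\leq m_0$.

If $s'>s+2m_0$, then $c_0(s')\subset R(s)$ and $c_1(s')\subset R'(s)$. A class represented in both regions is a multiple of $[c_0(s)]$. Being primitive with positive horizontal holonomy, $[c_0(s')]$ equals $[c_0(s)]$. Any two ordinary times are both at distance more than $2m_0$ from a third one, so all the classes agree. We have $v=s^+-s$, and $v\neq0$ because there is no closed horizontal leaf.

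(ii) Take an ordinary $s>0.9b$. A link of $[0,b']$ joins $R'(s)$ to $R(s)$, so it crosses the vertical side of $c_0(s)$ or of $c_1(s)$.

(iii) Over an interval of continuity of the return map to $\xi_k(J)$ which contains an ordinary time, the segments $\sigma_k$ fill a rectangle. Its vertical sides are glued with shift $v$, so it contains closed geodesics of class $\gamma$. Thus an ordinary time is deep unless it lies within $4|v|$ of an end of such an interval. The number of intervals is bounded.
\end{proof}

\subsection{Crossing a range with few links, proof of Theorem~\ref{thm:three}}\label{s:cross}
We choose $\eta$ small, then $K$ large, then $\eps_*$ small, all in terms of the stratum. Note that $N(b)>\eta b$ at $b=b_0$ and at $b=b_1$. Let $(b_-,b_+)$ be a maximal interval on which $N(b)<\eta b$. If $b_+\leq Kb_-$, then $N(b)\geq\eta b/K$ on this interval. So $[0,b]$ is linked except on finitely many such intervals, for which $b_+>Kb_-$. By Lemma~\ref{lem:match}, it is enough to fix one of these and to match some free link of $[0,b_+]$ with some free link of $[0,b_-]$.

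Lemma~\ref{lem:spiral} applies to every $b\in[b_-,b_+]$. Nearby values of $b$ have common ordinary times with the same curves, so $\gamma$ does not depend on $b$. Exchanging left and right if necessary, we assume $v>0$. Since $N(b_\pm)=\eta b_\pm$, parts (i) and (ii) of the lemma give
\begin{equation}\label{eq:v}
\eta b_-/2\leq v\leq C\eta b_-\leq C\eta b_+/K .
\end{equation}

A \emph{gate} is a window $[s,s+v]$ with $s$ ordinary and deep. Horizontal leaves can enter $R(s)$ only through $\xi_0[s,s+v]$, and can leave it only through $\xi_1[s,s+v]$. So all return segments of a gate are links, and $N=2v$ for a gate. Choose a gate $J_0$ for $[0,b_-]$. By averaging, choose a gate $J_1=[s_1,s_1+v]$ for $[0,b_+]$ with $0.4b_+\leq s_1\leq0.6b_+$ and $|J_1\setminus G|\leq100\eps_*v$. By \eqref{eq:v} we also have $|J_0\setminus G|\leq2\eps_*v/\eta$.

\paragraph{Step 1: loops with two sides.}
Let $D$ consist of an arc of $\xi_k[0,b_+]$, where $k\in\{0,1\}$, and of a horizontal segment. Suppose that both corner times are in $G$, that exactly one of them is in $J_1$, that the corners of $D$ and $SD$ are in $\CCC$, and that $D$ has zero intersection number with $\gamma$. We claim that $D$ is clean.

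The vertical sides of $D$ and $SD$ lie in opposite closed regions bounded by $c_k(s_1)$ and $c_{k+1}(s_1)$. A horizontal leaf crosses these two curves alternately and always in the same sense. Since $D$ and $SD$ have zero intersection with $\gamma$, each horizontal side stays in the region of the corresponding vertical side. Only one region contains $Z_0$, and a straight segment which stays in it has at most one passage. So $SD-D$ has at most two passages, and Lemma~\ref{lem:passages} proves the claim.

\paragraph{Step 2: from $[0,b_+]$ to $J_1$.}
The free links of $[0,b_+]$ have measure at least $c_0\eta b_+$. Discard those with an end time in $J_1$, which have measure at most $4v$. Each remaining link $\kappa$ lies in $R(s_1)$ or in $R'(s_1)$. It therefore has one end time before $J_1$ and one after $J_1$.

Discard also those whose earlier end time is not deep. By Lemma~\ref{lem:spiral}(ii), and by part (iii) applied to $[0,3b_+/4]$, they have measure at most $C(v+\eps_*b_+)$. The leaf through a deep end of $\kappa$ stays in $\CCC$ until it returns to the same trajectory. Hence $\kappa$ has length less than $w$, and both $\kappa$ and $S\kappa$ are contained in $\CCC$.

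Each remaining $\kappa$ lies in a link $\kappa^*$ of $J_1$. Two deep times at which $\kappa^*$ meets the same trajectory differ by at least $v$, because a vertical segment of length $v$ in $\CCC$ is met only once in each circuit of a leaf through the cylinders. So $\kappa^*$ contains at most $Cb_+/v$ of our links. Discarding those for which an end time of $\kappa^*$ is outside $G$ thus removes measure at most $C\eps_*b_+$.

By \eqref{eq:v}, some link $\kappa$ survives. The cycle of $\kappa$ and $\kappa^*$ is the sum of two loops, one on $\xi_0$ and one on $\xi_1$, whose horizontal sides are pieces of $\kappa^*$. Both lie in the closed region containing $\kappa^*$. By Step 1, $\kappa$ and $\kappa^*$ are matched.

\paragraph{Step 3: the links of a gate.}
All links of $J_0$ with end times in $G$ are matched, and the same holds for $J_1$. Indeed, take two such links, one in each region of the gate. The horizontal sides of their cycle $c$ point the same way, and its vertical sides lie in $\CCC$. So $c$ has exactly one passage. The same is true of $Sc$, whose intersection number with $\gamma$ is that of $c$. By Lemma~\ref{lem:passages}, $c$ is clean. Two links in the same region are compared through a link in the other region.

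\paragraph{Step 4: from $J_1$ to $[0,b_-]$.}
Take a link of $J_1$ in $R(s_1)$. It meets $\xi_1(J_0)$ once, and the preceding link on the same leaf meets $\xi_0(J_0)$ once. These two points bound a link of $J_0$. The correspondence preserves measure, so we can arrange that all four end times are in $G$. The cycle of the two links is again a sum of two loops as in Step 1, so the links are matched.

Finally, a window $J$ between $J_0$ and $[0,b_-]$ satisfies $N(J)\geq2v\geq\eta b_-$ and $|J\setminus G|\leq\eps_*b_-$. It is therefore linked. By Lemma~\ref{lem:match}, the free links of $J_0$ are matched with those of $[0,b_-]$. Together with Steps 2 and 3, this proves the theorem. \qed

\section{Almost periods via Rauzy--Veech induction}\label{s:periods}
In \S\ref{s:marker} we accelerate the induction so that, at each stage, orbits mostly repeat one fixed word. In \S\ref{s:offsets} we use this word to compare two orbits. In \S\ref{s:short} we show that a nonzero homology class with small holonomy cannot give an almost period.

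We identify $\ZZ^d$ with $H_1(X\setminus\Sigma,\ZZ)$. The \emph{class} of an orbit segment of $T$ is its vector of visits to the $d$ intervals, with a minus sign if it is traversed backwards. For $E\in\ZZ^d$ we use the following notation:
\begin{itemize}
\item $\bar E$ is its image in $L=\ZZ^d/\ker\Omega_\pi=H_1(X,\ZZ)$;
\item $w(E)=\langle\Omega_\pi\lambda,E\rangle$ is its displacement, which depends only on $\bar E$;
\item $h(E)$ is the sum of its coordinates.
\end{itemize}
The number $h(E)$ is the intersection number with an arc from $p_-$ to $p_+$. So $E\approx E'$ if and only if $\bar E=\bar E'$ and $h(E)=h(E')$. The loops around the singularities span $\ker\Omega_\pi$, and $h$ takes the values $0,\pm1$ on them.

\subsection{An acceleration of the induction}\label{s:marker}
The Rauzy class of $\pi$ contains a standard permutation $\pi_*$ \cite{Ra}: its first letter $A$ is sent to the last position and its last letter $Z$ to the first. We call the other letters \emph{middle} letters. All loops in the Rauzy diagram are based at $\pi_*$.

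\begin{lemma}\label{lem:word}
There is a word $U$ in the middle letters, containing all of them, with the following property. For all $M,M'\geq1$, some IET with permutation $\pi_*$ and integer lengths has a periodic itinerary $W$ made of blocks $\beta A^j$, with $j\in\{M,M+1\}$, whose first letters spell $Z^{M'}U$. The proportion of points with this itinerary, up to shift, tends to $1$ as $M'\to\infty$.
\end{lemma}

\begin{proof}
Let the middle intervals have total length $m$, and let $\sigma$ be their exchange of $[0,m)$. Put $\lambda_Z=M'$ and $N=m+M'$. Choose $\lambda_A\equiv-m-1\pmod N$ with $MN\leq\lambda_A<(M+1)N$. Runs of $A$ then have length $M$ or $M+1$. The first return map to the other letters is $x\mapsto\sigma(x)+1$ on $\ZZ/N\ZZ$, where $\sigma$ is extended by the identity. One of its cycles passes through $m,\dots,N-1,0$ and then stays in $[0,m)$ until it reaches $m$ again. Let $U$ be the itinerary of this last part.

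The cycle enters each irreducible block of $\sigma$ at its left end, and can leave the block only when $\sigma$ maps it to the right end. In each block with more than one letter, take the lengths close to a large multiple of a vector satisfying Keane's condition. The cycle then follows the orbit of the left endpoint under a minimal IET for a long time. So it visits every letter of the block before leaving.
\end{proof}

For almost every length vector, a long initial Rauzy path determines all words of a given length in the language. We can therefore fix a loop $\pp$ with positive matrix such that each return word after $\pp$ contains every two-letter word of the IET before $\pp$.

Next choose $M$ large in terms of $\pp$. Let $\eps_1>0$ be a small number, to be fixed in \S\ref{s:prime} in terms of $\pi$, and choose $M'$ large. Take a typical length vector close to the one in Lemma~\ref{lem:word}, and let $\rr$ be a long initial loop of its Rauzy path. Prolong $\rr$ so that the path $\pp\pp\rr$ cannot overlap itself. This can be done by adding a long run of moves of the type with which $\pp$ starts, followed by a long run of the other type.

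For almost every $\lambda$ the path $\pp\pp\rr$ occurs infinitely often. In its $n$-th occurrence, we call \emph{level $n$} the stage after the first $\pp$, and \emph{level $n^+$} the stage after the second. We use the following notation:
\begin{itemize}
\item $I_n$ is the inducing interval and $q_n$ is the least height of a tower at level $n$;
\item $|E|_n$ is the norm of $E$ in the basis given by the return words of level $n$;
\item $B_{n+1}$ is the matrix of the path from level $n$ to level $n+1$.
\end{itemize}
All heights at levels $n$ and $n^+$ are comparable to $q_n$, and $|I_n|$ is comparable to $1/q_n$, with constants depending only on $\pp$. Moreover $|I_n|\leq1/q_n$, $q_{n+1}\geq2q_n$, and $q_n/q_m$ is comparable to $\|B_{m+1}\cdots B_n\|$.

The paths between successive levels form a full shift with bounded distortion. It has an ergodic invariant probability equivalent to Lebesgue measure \cite{V82a}, \cite[Lemma 2.1]{AF}, and $\log\|B_n\|$ is integrable \cite{Zo}. In particular, $(\log q_n)/n$ almost surely has a finite positive limit.

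A point is \emph{$n$-periodic} if its itinerary at level $n^+$ agrees with a shift of $W^\infty$ for four periods in both directions. The typical vector chosen above is uniquely ergodic. So our choices ensure that, for some $C_0$,
\begin{equation}\label{eq:periodic}
\text{in each orbit segment of length $\geq C_0q_n$, the proportion of $n$-periodic points is $\geq1-\eps_1$.}
\end{equation}
Let $\ell_n$ be the total height of $W$ at level $n^+$. We may assume that $\ell_n\leq C_0q_n$. The base points of level $n^+$ whose itinerary starts with $W$ lie in an interval of length at most $2/(Mq_n)$, since $W$ starts with $Z$. From now on $C$ may depend on all these choices.

\subsection{Offsets}\label{s:offsets}
For $F\in L^1(\mu)$ and $t\in\ZZ$ put $\|t\|_F=\|F\circ T^t-F\|_1$. In what follows, $F$ is a \emph{level function}, meaning that it is constant on the floors of the towers of some level. We consider only later levels, and we assume that $\|1\|_F\geq\beta_0>0$.

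For a word $V$ in the letters of level $n^+$, let $F_V:\ZZ\to\RR$ be the periodic function read along $V^\infty$. Its period is the total height $h_V$ of $V$. Set
\[
N_V(j)=\frac1{q_n}\sum_{0\leq i<h_V}|F_V(i+j)-F_V(i)| .
\]
This function of $j$ is even, subadditive and periodic. For $0\leq j\leq q_n$, the value of $|F\circ T^j-F|$ depends only on the floor and on the next letter at level $n$. Every two-letter word of level $n$ occurs in $V$, and $|I_n|\leq1/q_n$. Hence
\begin{equation}\label{eq:local}
\|j\|_F\leq N_V(j)\qquad\text{for }|j|\leq q_n .
\end{equation}

\begin{lemma}\label{lem:spacer}
If $|j|\leq\ell_n/2$, then $|j|\leq Cq_nN_W(j)/\beta_0$.
\end{lemma}

\begin{proof}
Suppose first that $\ell_n/3\leq j\leq2\ell_n/3$. Since $M'$ is large, the shift by $j$ moves the part of $W$ spelled by $U$, with the adjacent runs of $A$, inside the part spelled by $Z^{M'}$.

Fix a middle letter $\beta$ and one of its occurrences. Choose an interval of length $h_A$ in the middle half of the preceding run of $A$, such that its shift by $j$ lies in a run of $A$, at distance at least $2h_A$ from the ends. Translate both intervals by $Mh_A+h_Z$. As $M$ is large, they land in the two following runs. The first has crossed $\beta$ and the second has crossed $Z$. So their relative phase modulo $h_A$ has changed by $h_\beta-h_Z$, and
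\[
N_A(h_\beta-h_Z)\leq2N_W(j).
\]

The loop around $p_-$ has bounded coordinates $(y_\beta)$ at level $n^+$, and $\sum y_\beta h_\beta=\pm1$. It lies in the kernel of $\Omega_{\pi_*}$, whose row $A$ gives $\sum_{\beta\neq A}y_\beta=0$. Modulo $h_A$, the number $1$ is thus a bounded integer combination of the numbers $h_\beta-h_Z$. By \eqref{eq:local} we get $\beta_0\leq N_A(1)\leq CN_W(j)$.

For general $j\neq0$, apply this to a multiple $k|j|\in[\ell_n/3,2\ell_n/3]$, and use $k\leq\ell_n/|j|$.
\end{proof}

\begin{definition}[reading]
A \emph{reading} of $(x,t)$ at level $n$ is a pair of integers $(a,a')$, with $|a|\leq2C_0q_n$ and $|a-a'|\leq\ell_n/2$, such that $T^ax$ and $T^{t+a'}x$ both start the middle copy of a word $WWW$ at level $n^+$. Its \emph{offset} is $j_n=a-a'$. Its \emph{class} $D_n$ is the class of the orbit segment from $T^ax$ to $T^{t+a'}x$.
\end{definition}

Readings exist by \eqref{eq:periodic}. Any readings of $(x,t)$ at levels $m\leq n$ satisfy
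\begin{equation}\label{eq:reading}
h(D_n)=t-j_n,\qquad |w(D_n)|\leq\frac2{Mq_n},\qquad |D_m-D_n|_m\leq C\frac{q_n}{q_m}.
\end{equation}
Similarly, the classes at level $n$ of readings of $(x,t)$ and $(T^ix,t)$ differ by a vector of norm at most $C(1+|i|/q_n)$.

Let $g^*(x)=\sup_{r\geq0}\frac1{2r+1}\sum_{|i|\leq r}|g(T^ix)|$ denote the maximal function of $g$. We say that $x$ is \emph{$\eps$-good for $t$} if $(F\circ T^t-F)^*(x)\leq\eps$. By the maximal ergodic inequality, the other points have measure at most $C\|t\|_F/\eps$. A reading of an $\eps$-good point has $N_W(j_n)\leq C\eps$. So if $\eps/\beta_0$ is small, Lemma~\ref{lem:spacer} and \eqref{eq:local} give
\begin{equation}\label{eq:offset}
|j_n|\leq C\eps q_n/\beta_0,\qquad \|j_n\|_F\leq C\eps .
\end{equation}

\subsection{Classes with small holonomy}\label{s:short}
Let $H$ be the image of $\Omega_{\pi_*}$, which is dual to $L\otimes\RR$, and let $H^+$ be its cone of nonnegative vectors. A class $\bar E\neq0$ is \emph{decided} at level $m$ if, in the coordinates of level $m$, it has no zero on $H^+\setminus\{0\}$.

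The vector of heights at level $m$ has comparable coordinates. It stays at bounded distance from $H$, because $h$ is bounded on the loops around the singularities. So there is $\delta_0>0$ such that, for large $m$,
\begin{equation}\label{eq:decided}
|h(E)|\geq\delta_0q_m-C|E|_m\qquad\text{if $\bar E$ is decided at level $m$.}
\end{equation}

\begin{lemma}\label{lem:decide}
There are $r_0$ and $\theta_0>0$ such that, conditionally on the path after level $m$, any nonzero class given in the coordinates of level $m$ is decided at level $m-r_0$ with probability at least $\theta_0$.
\end{lemma}

\begin{proof}
Each matrix $B_i$ has a fixed positive factor. So along any backward infinite sequence of steps, the nested cones $B_0^{\top}B_{-1}^{\top}\cdots B_{-r}^{\top}H^+$ shrink to a ray. The span of these rays is invariant under all the possible matrices $B^\top$.

Up to conjugation by $\pp$, the steps generate the group of all loops at $\pi_*$, since $\pp\pp\rr$ followed by any loop is a concatenation of steps. By Avila and Viana \cite{AV} the action of these loops on $H$ is twisting, and in particular irreducible. Hence the rays span $H$. By compactness there is a finite list of sequences of $r_0$ steps such that every nonzero class is decided after one of them. Bounded distortion gives $\theta_0$.
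\end{proof}

We call a level $m$ \emph{$(k,K)$-regular} if $q_{m+k}\leq Kq_m$ and
\[
|h(E)|\geq q_m/K\qquad\text{whenever $\bar E\neq0$ and $|E|_m\leq k\,q_{m+k}/q_m$.}
\]
Fix $k$. Consider the event that all nonzero classes of norm at most $Ck\|B_{m+1}\cdots B_{m+k}\|$ are decided at level $m-r$, and that $\|B_{m-r+1}\cdots B_{m+k}\|\leq K'$. This event is stationary. By Lemma~\ref{lem:decide}, its probability is as close to $1$ as we wish when $r$, and then $K'$, are large. By \eqref{eq:decided} it implies $(k,K)$-regularity for some $K$ and all large $m$.

\begin{proposition}\label{prop:short}
For almost every $\lambda$ there is $c>0$ with the following property. Let $F$ be a level function with $\|1\|_F\geq\beta_0$, and let $n$ be large enough in terms of $F$. If $E\in\ZZ^d$ satisfies
\[
|h(E)|\leq q_n/2,\qquad |w(E)|\leq4/(Mq_n),\qquad |E|_n\leq e^{cn},\qquad \|h(E)\|_F\leq c\beta_0,
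\]
then $\bar E=0$.
\end{proposition}

\begin{proof}
Suppose that $\bar E\neq0$, and put $t=h(E)$. Let $Y$ be the set of starting points of orbit segments of length less than $q_n$ whose class has image $\bar E$. Such a segment moves its starting point by $w(E)$, and ends on a different floor of level $n$. So $Y$ lies within $|w(E)|$ of the ends of the floors. As $M$ is large in terms of $\pp$, the set $\bigcup_{|i|\leq q_n}T^iY$ has measure at most $1/2$. Choose a point $x$ outside this set which is $Cc\beta_0$-good for $t$.

For $0.9n\leq m\leq n$ take a reading of $(x,t)$ at level $m$, and put $E_m=E-D_m$. Then $h(E_m)=j_m$, so $|h(E_m)|\leq Ccq_m$ by \eqref{eq:offset}. By the choice of $x$, there is a constant $n_1$ such that $\bar E_m\neq0$ for $m\leq n-n_1$. Also $|E_m|_m\leq Ce^{cn}q_n/q_m=o(q_m)$ when $c$ is small. So \eqref{eq:decided} gives:
\begin{equation}\label{eq:chain}
\text{$\bar E_m$ is nonzero and undecided at level $m$ for $0.9n\leq m\leq n-n_1$.}
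\end{equation}

The \emph{code} of this chain is the list formed by $\bar E_n$, in the coordinates of level $n$, and by the differences $\bar E_m-\bar E_{m+1}$, in the coordinates of level $m$. Its \emph{cost} is the sum of $\log(1+|y|)$ over its entries $y$. By \eqref{eq:reading}, the entry at $m$ has norm at most $C\|B_{m+1}\|$. Fix $k$ large. The entry vanishes if $m$ is $(k,K)$-regular and $c$ is small in terms of $K$. Given $\eta>0$, the ergodic theorem and the integrability of $\log\|B_m\|$ thus allow us to choose $K$, and then $c$, so that the cost is at most $\eta n$ for all large $n$.

It remains to show that, for small $\eta$, almost surely only finitely many $n$ admit a code of cost at most $\eta n$ satisfying \eqref{eq:chain}. For every $s>0$, the number of codes of such cost is at most
\[
e^{s\eta n}\Bigl(\sum_{y\in L}(1+|y|)^{-s}\Bigr)^{n}.
\]
Its exponential growth rate is arbitrarily small if we take $s$ large and then $\eta$ small.

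Fix one code. It has at most $C\eta n$ nonzero entries. So the range in \eqref{eq:chain} contains at least $n/(20r_0)$ disjoint stretches of $r_0$ steps on which the chain is constant. The coordinates of $\bar E_m$ at level $m$ depend only on the code and on the path after level $m$. Applying Lemma~\ref{lem:decide} to these stretches, from the last to the first, we see that \eqref{eq:chain} has probability at most $(1-\theta_0)^{n/(20r_0)}$. The Borel--Cantelli lemma concludes the proof.
\end{proof}

\section{Absence of factors, proof of Theorem~\ref{thm:prime}}\label{s:prime}
In \S\ref{s:levels} we select levels at which offsets are well defined. In \S\ref{s:equal} we apply Theorem~\ref{thm:three} between consecutive levels of this kind. We conclude in \S\ref{s:end}.

Fix a suspension datum for $\pi$ with rationally independent coordinates. Then $X$ has no horizontal saddle connection, and the return times of its vertical flow $\varphi$ to $I$ are bounded above and below in terms of $\pi$. We choose $\eps_1<1/100$ much smaller than $\eps_*$, in terms of these bounds.

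\subsection{A sequence of levels}\label{s:levels}
Choose $C_1$ much larger than $C_0$, and $C_2$ much larger than $C_1$. Almost every IET has no periodic point, even among one-sided limits of orbits. So there is $\delta>0$ such that the condition
\begin{equation}\label{eq:sep}
|T^iz-z|\geq\delta/q_n\qquad\text{whenever $z,T^iz\in I_n$ and $0<i\leq3C_2q_n$}
\end{equation}
follows from a stationary event of probability more than $1/2$. Choose $k$ large in terms of $C_2$, with $2^{-k}<\delta/3$, and then $K$ large. Let $\RRR$ be the set of $(k,K)$-regular levels satisfying \eqref{eq:sep}. Almost surely $\RRR$ is infinite, and its consecutive elements $n<n'$ satisfy $\log(q_{n'}/q_n)=o(n)$.

Fix a typical $\lambda$, and let $f$ be a nonconstant indicator function. Since $T$ is weakly mixing \cite{V84}, we have $\|i\|_f>0$ for $i\neq0$. Put $\beta_0=\frac12\min_{1\leq i\leq C_3}\|i\|_f$, where $C_3$ is large in terms of $C_2$. Choose $\eps_2$ small in terms of all the previous constants. Finally, choose a level function $F$ with $\|F-f\|_1$ much smaller than $\eps_1\eps_2$. Then $\|i\|_F\geq\beta_0$ for $1\leq i\leq C_3$.

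From now on \emph{good} means $\eps_2$-good. We remove from $\RRR$ finitely many levels, which depend on $F$ but not on $x$ or $t$.

\begin{lemma}\label{lem:offset}
Let $n\in\RRR$ and let $x$ be good for $t$.
\begin{itemize}
\item[(i)] Each reading of $(x,t)$ at level $n$ has $|w(D_n)|<\delta/(3q_n)$.
\item[(ii)] All readings at level $n$ of the pairs $(T^ix,t)$, where $|i|\leq C_2q_n$ and $T^ix$ is good, have equivalent classes. In particular they have the same offset $j_n(x,t)$.
\item[(iii)] If also $T^tx$ is good for $t'$ and $x$ is good for $t+t'$, then $j_n(x,t+t')=j_n(x,t)+j_n(T^tx,t')$.
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{eq:reading}, \eqref{eq:offset} and regularity we have $\bar D_n=\bar D_{n+k}$. This gives (i), because $|w(D_{n+k})|\leq2^{-k}/q_n$.

In (ii), the difference $E$ of two classes has $|E|_n\leq CC_2$ and $|h(E)|<q_n/K$. So $\bar E=0$, and therefore $|h(E)|\leq C_3$. As $\|h(E)\|_F\leq C\eps_2<\beta_0$, we get $h(E)=0$.

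For (iii), take the readings near a time at which all three orbits are $n$-periodic. The offsets add up modulo $\ell_n$, and they are small.
\end{proof}

\subsection{Offsets do not alternate}\label{s:equal}
We say that $x$ is \emph{very good for $t$} if the indicator of the set of points which are not good for $t$ has maximal function at most $\eps_1$ at $x$. The other points have measure at most $C\|t\|_F/(\eps_1\eps_2)$.

\begin{proposition}\label{prop:equal}
Let $n\in\RRR$ and $t\in\ZZ$. For almost every $x$ such that $x$ and $T^tx$ are very good for $t$,
\[
j_n(x,t)=j_n(T^tx,t).
\]
\end{proposition}

\begin{proof}
Put $x_i=T^{it}x$, and let $D_n^i$ be the class of a reading of $(x_i,t)$ for $i=0,1$. We prove that $D_n^0\approx D_n^1$ by downward induction on $n\in\RRR$. If $q_n$ is much larger than $|t|$, both classes vanish. So let $n<n'$ be consecutive in $\RRR$, and suppose that $D_{n'}^0\approx D_{n'}^1$.

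\emph{The classes in the closed surface.}
The difference $D_n^1-D_n^0$ is equivalent to $(D_n^1-D_{n'}^1)-(D_n^0-D_{n'}^0)$, whose norm at level $n$ is at most $Cq_{n'}/q_n=e^{o(n)}$. By \eqref{eq:reading} and \eqref{eq:offset}, Proposition~\ref{prop:short} applies, so $\bar D_n^0=\bar D_n^1$. For the same reason, all readings at level $n$ of good points $T^lx_0$ and $T^lx_1$ with $|l|\leq C_2q_{n'}$ have this same image in $L$. Let $\tau$ be its vertical holonomy and $u$ its displacement. The two base points $z,z'$ of any such reading satisfy $z'=\varphi_\tau z=\psi_uz$. Define $\tau'$ and $u'$ in the same way at level $n'$.

\emph{The three trajectories.}
Put $b_0=C_1q_n$, $b_1=C_1q_{n'}$, and
\[
\xi_i(s)=\psi_{i\zeta}\,\varphi_{s+i\tau}(x),\qquad i=0,1,2 .
\]
Here $\zeta$ is generic, so that the three segments are disjoint, and so small that none of the finitely many itineraries involved is changed. We add $\zeta$ to $u$ and to $u'$. The point $\xi_i(0)$ corresponds to an iterate of $x_i$ of order $O(C_0q_n)$.

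Let $G$ be the set of $s$ such that, for $i=0$ and $i=1$, the point $\xi_i(s)$ lies in the first of the two copies of $W$ matched by a reading of a good point at level $n$. Along these copies the two orbits cross the same rectangles. So (H1) holds. The loop in (H2) is a difference of two classes of readings, so (H2) holds as well. Since $x_0$ and $x_1$ are very good, \eqref{eq:periodic} shows that $|[0,b]\setminus G|\leq\eps_*b$ for $b_0\leq b\leq b_1$.

\emph{The links at the two ends.}
For most $s\in[0,b_1]$, a reading of a good point at level $n'$ gives a horizontal segment $\kappa$ of signed length $u'$ from $\xi_0(s)$ to $\xi_1(s+\tau'-\tau)$. Note that $|\tau'-\tau|=O(C_0q_{n'})$ is small compared with $b_1$. For a set of $s$ of measure at least $b_1/2$, the following also hold:
\begin{itemize}
\item both end times of $\kappa$ are in $G$;
\item $S\kappa$ comes from a reading of a good point for the second pair;
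\item the rectangles of level $n'^+$ containing $\kappa$ and $S\kappa$ each contain strands of the three trajectories, in the order $\xi_0,\xi_1,\xi_2$, at successive displacements $u'$.
\end{itemize}
By \eqref{eq:sep} and Lemma~\ref{lem:offset}(i), no other strand passes between these three. So these segments $\kappa$ are free links of $[0,b_1]$. In the same way, readings at level $n$ give free links of $[0,b_0]$ of measure at least $b_0/2$.

\emph{Conclusion.}
Take one link of each kind, and let $c$ be their cycle. By Lemma~\ref{lem:offset}(ii), for a suitable orientation, $c\approx D_n^0-D_{n'}^0$ and $Sc\approx D_n^1-D_{n'}^1$. Theorem~\ref{thm:three} says that $Sc\approx c$. Hence $D_n^0\approx D_n^1$.
\end{proof}

\subsection{Offsets vanish}\label{s:end}
\begin{lemma}\label{lem:zero}
Let $n\in\RRR$. If $\|t\|_f$ is small enough in terms of $n$, then the points $x$ for which $x$ and $T^tx$ lie on the same floor of level $n^+$ have measure at least $2/3$.
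\end{lemma}

\begin{proof}
It suffices to show that any sequence $(t_r)$ with $\|t_r\|_f\to0$ has a subsequence along which the conclusion holds. Put $\eta=10^{-3}$. For each fixed $i$ we have $\limsup_r\|it_r\|_F\leq2\|F-f\|_1$. By the choice of $F$, the points which are not very good for $it_r$ eventually have measure less than $\eta/3$.

Select readings by a fixed rule. The offset of $(x,t)$ is then a function $J(\omega,\omega')$ of the cells $\omega\ni x$ and $\omega'\ni T^tx$ of a finite partition which does not depend on $t$. After passing to a subsequence, the process formed by the cells of the points $T^{it_r}x$ converges in law to a stationary process $(\omega_i)_{i\in\ZZ}$. Write $J_{i,l}=J(\omega_i,\omega_l)$. By Lemma~\ref{lem:offset}(iii) and Proposition~\ref{prop:equal}, each identity
\[
J_{i,l}+J_{l,m}=J_{i,m},\qquad J_{0,m}=J_{m,2m}
\]
holds with probability at least $1-\eta$.

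Draw an extra cell $\omega_*$ according to the limiting empirical distribution of $(\omega_i)$, and put $y_i=J(\omega_*,\omega_i)$. This is a stationary process with finitely many values. By the ergodic theorem, each identity $J_{i,l}=y_l-y_i$ has probability at least $1-\eta$. So for each $m$, the values $y_0,y_m,y_{2m}$ form an arithmetic progression with probability at least $1-3\eta$.

Let $a$ be a shift-invariant random integer. Let $\Delta(m)$ be the probability that exactly one of $y_0,y_m$ is at least $a$. An arithmetic progression is monotone, so $\Delta(2m)\geq2\Delta(m)-6\eta$. As $\Delta$ is bounded, this forces $\Delta(m)\leq6\eta$ for all $m$. Averaging over $m$ gives
\[
\mathbb E\,[\,2\nu_a(1-\nu_a)\,]\leq6\eta,
\]
where $\nu_a$ is the frequency of the indices $i$ with $y_i\geq a$.

Choose $a$ with $\nu_a\geq1/2\geq\nu_{a+1}$, and apply this bound to $a$ and to $a+1$. We find that $y_0\neq a$ with probability at most $12\eta$. Hence $J_{0,1}=0$ with probability at least $1-25\eta$. Finally, if $x$ is good, the offset is zero, and $x$ and $T^{t_r}x$ are $n$-periodic, then they lie on the same floor. Since $1-26\eta-2\eps_1>2/3$, the lemma follows.
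\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:prime}]
Almost every IET is rigid and of rank one by intervals \cite{V84}. For such a map, the Markov operator of any self-joining is a strong limit of convex combinations of powers of the Koopman operator $U_T$ \cite{CE}.

Consider a nontrivial factor, and let $f$ be a nonconstant indicator function which is measurable with respect to it. Let $\rho$ be the relatively independent self-joining over the factor. Its Markov operator $P$ is the conditional expectation. Write $P=\lim_r\sum_ta_r(t)U_T^t$, where each $a_r$ is a probability on $\ZZ$. Since $Pf=f$, we have $\sum_ta_r(t)\|t\|_f\to0$.

By Lemma~\ref{lem:zero}, for each $n\in\RRR$, the pairs lying on a common floor of level $n^+$ have $\rho$-measure at least $2/3$. The floors shrink to points, so the diagonal has $\rho$-measure at least $2/3$. By ergodicity, the conditional measures over the factor are either all nonatomic or all uniform on the same finite number $N$ of points. The diagonal then has measure $0$ or $1/N$. So $N=1$, and the factor is the whole system.
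\end{proof}

\section{Split permutations, proof of Theorem~\ref{thm:split}}\label{s:split}
We first transfer the example of \S\ref{s:torus} to any split permutation, and then iterate it.

\begin{lemma}\label{lem:alternate}
Let $\pi$ be split. For almost every $\lambda$, every even $M>0$ and every $\eps>0$, there is an integer $j$ such that, outside a set of measure $\eps$,
\[
\min_{\pm}|T^jx-T^{\pm M/2}x|<\eps\qquad\text{and}\qquad|T^{2j}x-x|<\eps .
\]
\end{lemma}

\begin{proof}
Take a surface in $\MMM(\pi)$ with two horizontal cylinders whose cores separate $p_-$ from $p_+$. Choose a vertical crossing of each of the two complementary parts, and join these crossings inside the cylinders to get a closed curve transverse to the horizontal. Insert a wide band along this curve. The result is a flat torus in which two rectangles have been replaced by patches, one containing $p_-$ and the other $p_+$. Within $\MMM(\pi)$ we can shrink the patches, move them, and deform the torus. So $\MMM(\pi)$ contains the torus of \S\ref{s:torus}, with arbitrarily small patches at its marked points.

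On this surface, most vertical segments of lengths $a/2$ and $a$ close up horizontally into loops whose classes in the closed surface are $\gamma$ and $2\gamma$, for a fixed $\gamma$. Their intersection numbers with a suitable arc from $p_-$ to $p_+$ are $0$ or $M$ in the first case, and $M$ in the second. These properties persist on an open set of surfaces, if the lengths are adjusted to the holonomy of $\gamma$.

The Teichm\"uller flow is ergodic on the unit area locus of $\MMM(\pi)$ \cite{Ma,V82a}. So for almost every $\lambda$, some suspension visits this open set at arbitrarily large times. Changing the arc adds to the intersection number a linear function of the class in the closed surface. We thus get an integer $j$ and an arbitrarily small $u$ such that, for most $x$,
\[
T^{j\mp M/2}x=x+u\ \text{ for one of the two signs},\qquad T^{2j}x=x+2u .
\]
Since $T^{\pm M/2}$ are continuous almost everywhere, the lemma follows.
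\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:split}]
Put $\varrho(i,j)=\int|T^ix-T^jx|\,d\mu$, and note that $\varrho(j,-j)=\varrho(2j,0)$. Fix positive numbers $\eps_l$ whose sum is much smaller than $\int\min_\pm|T^{\pm1}x-x|\,d\mu$. Start with $j_0=1$, and obtain $j_{l+1}$ from Lemma~\ref{lem:alternate} with $M=2|j_l|$ and $\eps=\eps_{l+1}$. For $l\geq1$ we get
\[
\varrho(2j_l,0)\leq2\eps_l,\qquad \varrho(j_{l+1},j_l)\leq2\eps_l+2\eps_{l+1}.
\]
Moreover $\varrho(j_l,0)$ stays bounded away from zero, so that $j_l\neq0$ at each step.

The maps $T^{j_l}$ therefore converge in measure to a measure preserving map $Q$ which commutes with $T$, differs from the identity, and satisfies $Q^2=\mathrm{id}$. The $Q$-invariant sets form a proper factor. It is nontrivial because the function $\min(x,Qx)$ is not constant.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Ag} O.~N. Ageev, \emph{The generic automorphism of a Lebesgue space conjugate to a $G$-extension for any finite abelian group $G$}, Dokl. Akad. Nauk 374 (2000).
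\bibitem{AF} A.~Avila and G.~Forni, \emph{Weak mixing for interval exchange transformations and translation flows}, Ann. of Math. 165 (2007).
\bibitem{AV} A.~Avila and M.~Viana, \emph{Simplicity of Lyapunov spectra: proof of the Zorich--Kontsevich conjecture}, Acta Math. 198 (2007).
\bibitem{CE} J.~Chaika and A.~Eskin, \emph{Self-joinings for 3-IETs}, J. Eur. Math. Soc. 23 (2021), arXiv:1805.11167.
\bibitem{CK} J.~Chaika and B.~Kra, \emph{A prime system with many self-joinings}, J. Mod. Dyn. 17 (2021), arXiv:1902.02421.
\bibitem{DU} V.~Delecroix and C.~Ulcigrai, \emph{Diagonal changes for surfaces in hyperelliptic components}, Geom. Dedicata 176 (2015), arXiv:1310.1052.
\bibitem{dJ} A.~del Junco, \emph{A family of counterexamples in ergodic theory}, Israel J. Math. 44 (1983).
\bibitem{FHZ} S.~Ferenczi, C.~Holton and L.~Zamboni, \emph{Joinings of three-interval exchange transformations}, Ergodic Theory Dynam. Systems 25 (2005).
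\bibitem{FZ} S.~Ferenczi and L.~Zamboni, \emph{Eigenvalues and simplicity of interval exchange transformations}, Ann. Sci. \'Ec. Norm. Sup\'er. 44 (2011).
\bibitem{Ki} J.~King, \emph{The commutant is the weak closure of the powers, for rank-1 transformations}, Ergodic Theory Dynam. Systems 6 (1986).
\bibitem{Ma} H.~Masur, \emph{Interval exchange transformations and measured foliations}, Ann. of Math. 115 (1982).
\bibitem{Ra} G.~Rauzy, \emph{\'Echanges d'intervalles et transformations induites}, Acta Arith. 34 (1979).
\bibitem{Ro} D.~Robertson, \emph{Mild mixing of certain interval exchange transformations}, Ergodic Theory Dynam. Systems 39 (2019).
\bibitem{V82a} W.~Veech, \emph{Gauss measures for transformations on the space of interval exchange maps}, Ann. of Math. 115 (1982).
\bibitem{V82b} W.~Veech, \emph{A criterion for a process to be prime}, Monatsh. Math. 94 (1982).
\bibitem{V84} W.~Veech, \emph{The metric theory of interval exchange transformations I. Generic spectral properties}, Amer. J. Math. 106 (1984).
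\bibitem{Zo} A.~Zorich, \emph{Finite Gauss measure on the space of interval exchange transformations. Lyapunov exponents}, Ann. Inst. Fourier 46 (1996).
\end{thebibliography}

\end{document}
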